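\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\numberwithin{equation}{section}
\newcommand{\T}{\mathcal T}
\newcommand{\Tb}{\overline{\mathcal T}}
\newcommand{\Qb}{\overline{\mathcal Q}}
\newcommand{\QFh}{\widehat{QF}}
\newcommand{\K}{\mathcal K}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\dwp}{d_{WP}}
\newcommand{\Core}{\mathrm{Core}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\im}{\operatorname{Im}}

\title{The completion of quasifuchsian space in the pressure metric}
\author{Claude}
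\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We describe the metric completion of the quasifuchsian space of a closed surface in the pressure metric. Bers' parameterization extends continuously to the product of two augmented Teichm\"uller spaces, and Hausdorff dimension extends continuously to the completion. Outside the closure of the Fuchsian locus, the completion consists of an open set of pairs of noded surfaces, on which no identifications occur, together with a real tree. The root of the tree is the limit of every sequence whose convex core volumes diverge.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We describe the completion $\QFh$ of quasifuchsian space $QF(S)$ in the pressure metric, where $S$ is a closed oriented surface of genus at least two. The description is exact outside the closure of the Fuchsian locus. It is a three-dimensional counterpart of Masur's theorem \cite{Masur} that the Weil--Petersson completion of Teichm\"uller space $\T$ is the augmented Teichm\"uller space $\Tb$.

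Bridgeman and Taylor \cite{BT} extended the Weil--Petersson form to $QF(S)$, McMullen \cite{McM08} interpreted it thermodynamically, and Bridgeman \cite{Br10} determined where it degenerates. Pressure metrics were then built for Anosov representations by Bridgeman, Canary, Labourie and Sambarino \cite{BCLS}, and for quasifuchsian groups with cusps by Bray, Canary and Kao \cite{BCK}. The spaces studied in \cite{BCK} appear below as boundary strata.

Bridgeman, Canary and Sambarino \cite[Problem 5]{BCS} raised the problem of understanding the completions of pressure metrics. There are results for bordered surfaces by Xu \cite{Xu}, for outer space by Aougab, Clay and Rieck \cite{ACR}, and for Hitchin components by Blayac, Hamenst\"adt, Marty and Monti \cite{BHMM}. The closest result to ours is the theorem of Fioravanti, Hamenst\"adt, J\"ackel and Zhang that $QF(S)$ has finite pressure diameter. We know their work only through the account in \cite{BHMM}, and we do not use it.

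The difficulty is that the pressure form is an asymptotic variance, and the estimates supplied by a Markov coding deteriorate as the group degenerates. We therefore avoid codings. Our upper bounds come from potential theory, and our lower bounds from test functions supported near a single point of the manifold.

Let $\Qb=\Tb\times\Tb$, with the product Weil--Petersson metric. The curves which are nodes of both coordinates of $p\in\Qb$ cut $S$ into the \emph{pieces} of $p$. Let $h$ denote the Hausdorff dimension of the limit set.

\begin{thm*}[Theorem \ref{extension} and Proposition \ref{max}]
Bers' parameterization $\T\times\T\to QF(S)$ extends to a uniformly continuous map $\Phi:\Qb\to\QFh$. The function $h$ extends to a uniformly continuous function on $\Qb$, whose value at $p$ is the largest of the dimensions associated to the pieces of $p$.
\end{thm*}

A \emph{domain} is a component of the complement of a multicurve, other than a pair of pants. Let $Z\subset\Qb$ be the set of pairs for which there are two disjoint domains whose boundary curves are nodes of both coordinates. At such a point one domain can keep $h$ constant while the other moves, and this motion costs nothing. What survives is the way in which the sublevel sets of $h$ merge.

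Let $Z^*$ be obtained from $Z$ by deleting the points $(X,X)$ with $X$ maximally noded. We define the \emph{merge tree} $\mathbb T$. A point of height $t\in(1,2)$ is an increasing family $(C_u)_{t<u<2}$, where $C_u$ is a path component of $Z^*\cap\{h<u\}$. We add a root of height $2$. The distance between points of heights $t$ and $t'$ is $2u_0-t-t'$, where $u_0$ is the infimum of the $u$ at which their families agree, and $u_0=2$ if they never do. This makes $\mathbb T$ a real tree.

\begin{thm*}[Theorem \ref{main}]
Hausdorff dimension extends to a continuous function $h:\QFh\to[1,2]$, and the following hold.
\begin{enumerate}
\item The set $h^{-1}(2)$ is a single point $*$, and $h^{-1}(1)$ is the closure of the Fuchsian locus.
\item The map $\Phi$ takes $U=\{p\in\Qb-Z\ |\ h(p)>1\}$ homeomorphically onto an open subset of $\QFh$.
\item The complement of $\Phi(U)$ in $\{h>1\}$ is equivariantly homeomorphic to $\mathbb T$, by a map taking $h$ to height. If $p\in Z$ and $h(p)>1$, then $\Phi(p)$ corresponds to the family of components containing $p$.
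\end{enumerate}
\end{thm*}

In particular, the completion cannot distinguish between ending laminations. We also recover the finiteness of the diameter.

\begin{cor*}[Corollary \ref{root}]
A sequence in $QF(S)$ converges to $*$ if and only if the volumes of its convex cores tend to infinity. This applies to every sequence whose algebraic limit is geometrically infinite. The point $*$ is fixed by $\Mod(S)$, and $\QFh$ has finite diameter.
\end{cor*}

One part of the completion is left open. We show that some strata of noded Fuchsian surfaces are collapsed to points, but we do not determine the closure of the Fuchsian locus completely.

\medskip\noindent{\bf Related ideas:}
Ransford \cite{Ran} and Astala \cite{Ast} exploited the fact that the reciprocal of dimension is an infimum of harmonic functions. Its relation to the pressure form underlies Bridgeman's proof \cite{Br10} that $h$ has no local maxima. We pass from a potential to a distance by Morrey's argument, as is done in K\"ahler geometry \cite{Li}. Our collar estimate is in the spirit of McMullen \cite{McM91}, and our use of eigenfunctions in geometric limits follows the continuity theorems of Canary--Taylor \cite{CT} and McMullen \cite{McM99}. The principle that a subsurface which does not carry the entropy can be deformed cheaply appears in \cite{ACR,BHMM}.

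\section{Background}

\subsection{Quasifuchsian space}
We write $\rho=Q(X,Y)$ for the representation of $\pi_1(S)$ which simultaneously uniformizes $X,Y\in\T$. Its image is $\Gamma_\rho$, its limit set is $\Lambda_\rho$, and the complementary domains $\Omega^+_\rho$ and $\Omega_\rho^-$ cover $X$ and $Y$. The manifold $N_\rho=\HH^3/\Gamma_\rho$ has convex core $\Core(\rho)$. Exchanging $X$ and $Y$ preserves all lengths, so statements proved for $X$ also hold for $Y$.

Let $d_T$ be the larger of the Teichm\"uller distances in the two factors. Any two points of $QF(S)$ have the form $f(0),f(z)$, where $f:\DD\to QF(S)$ is holomorphic and $|z|=\tanh d_T$. The letters $c$ and $C$ denote positive constants which depend only on $S$ and on parameters that have been fixed.

The dimension $h(\rho)$ lies in $[1,2)$, and the bottom of the spectrum of $N_\rho$ is $\lambda_0=h(2-h)$, see \cite{Sul87}. We set
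$$w=\frac1h-\frac12\qquad\text{and}\qquad\K_\epsilon=\{\rho\ |\ 1+\epsilon\le h(\rho)\le2-\epsilon\}.$$
Note that $w$, $\lambda_0$ and $2-h$ are comparable.

Take a base point $o$ as the origin of the ball model. Let $B_\eta$ be the Busemann function which vanishes at $o$ and decreases towards $\eta$, and let $D(\xi,\eta)=|\xi-\eta|^2$. Then
\begin{equation}\label{buse}
B_\xi(q)+B_\eta(q)=\log(D(\xi,\eta)/4)+2\log\cosh\mathrm{dist}(q,\overline{\xi\eta}).
\end{equation}
Let $\mu$ be the Patterson--Sullivan probability measure at $o$, see \cite{Sul79}. Put $dm=D^{-h}d\mu\,d\mu$, and let $|m|$ be the mass of the Bowen--Margulis measure $dm\,ds$ on $T^1N_\rho$. The function $\varphi(q)=\int e^{-hB_\eta(q)}d\mu(\eta)$ is a positive eigenfunction on $N_\rho$ with eigenvalue $\lambda_0$, and $\varphi(o)=1$. If $h>1$, integrating \eqref{buse} gives
\begin{equation}\label{mass}
\|\varphi\|_2^2=\frac{4^h\pi}{h-1}\,|m|.
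\end{equation}

\subsection{The pressure form}
Let $I(\rho,\rho')$ be the limit, as $T\to\infty$, of the average of $\ell_{\rho'}(\gamma)/\ell_\rho(\gamma)$ over the conjugacy classes with $0<\ell_\rho(\gamma)\le T$. The function $J(\rho,\rho')=I(\rho,\rho')h(\rho')/h(\rho)$ is analytic and satisfies $J\ge1$. The pressure form $\PP$ at $\rho$ is the Hessian of $J(\rho,\cdot)$, and we write $d$ for its path metric.

Suppose that $v$ is tangent to a path $\rho_t$ at $\rho_0=\rho$. Let $f$ be a H\"older function on the nonwandering set of the geodesic flow whose periods are $\frac{d}{dt}\big|_{0}\,h(\rho_t)\ell_{\rho_t}(\gamma)$. Then $f$ has mean zero for the normalized Bowen--Margulis measure, and its asymptotic variance is $h\,\PP(v,v)$. For these facts see \cite{Br10,BCLS}.

\subsection{Augmented Teichm\"uller space}
We use the following facts, see \cite{Wol,HK}. The quotient $\Tb/\Mod(S)$ is compact. The surfaces noded along a multicurve $\sigma$ form a closed convex set, isometric to the product of the spaces $\Tb(A)$ over the components $A$ of $S-\sigma$. A surface is close to this set if and only if the curves of $\sigma$ are short on it.

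Accordingly, the pairs noded along $\sigma$ in both coordinates form a \emph{closed stratum} $\prod_A\Qb(A)$ of $\Qb$. The product $\prod_AQF(A)$ is dense in it, where $QF(A)$ is the space of \cite{BCK}. The set $Z$ is closed. Near each of its points it is a finite union of closed strata through that point.

If $X_0\in\Tb$ has $k$ nodes, plumbing gives a holomorphic map $F(s,z)\in\T$. Here $s$ lies in a polydisk in the stratum of $X_0$, centered at $0$, and $z\in\CC^k$ has large imaginary parts. The surface $F(s,z)$ contains a flat cylinder of circumference $1$ and height $\im z_i$ about the $i^{\rm th}$ curve, and $z_i$ is varied by stretching and shearing this cylinder. A sequence in $\T$ converges to $X_0$ exactly when it eventually has the form $F(s,z)$ with $s\to0$ and all $\im z_i\to\infty$.

\subsection{Convex cores}
We collect the results we need about Kleinian groups.

\begin{theorem}\label{facts}
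Let $\rho=Q(X,Y)$.
\begin{enumerate}
\item {\rm(Canary \cite{Can}, Bridgeman \cite{Br98})} The $r$-neighborhood of $\Core(\rho)$ has volume at most $C_r/w(\rho)$.
\item {\rm(Canary \cite{Can}, Burger--Canary \cite{BC}, Brock \cite{Brock})} Along a sequence, the conditions $h\to2$, $\mathrm{vol}(\Core)\to\infty$ and $\dwp(X,Y)\to\infty$ are equivalent.
\item {\rm(Brock--Bromberg \cite{BB})} The two components of $\partial\Core(\rho)$ are at distance at least $c\,d_{\mathcal C}(X,Y)-C$, where $d_{\mathcal C}$ is the distance in the curve complex between curves of bounded length on $X$ and on $Y$.
\item {\rm(Masur--Minsky \cite{MM}, Minsky \cite{Min})} There are pants decompositions $P_0,\ldots,P_k$, consecutive ones differing by an elementary move, whose curves have length at most $C$ in $N_\rho$, and such that $P_0$ and $P_k$ have length at most $C$ on $X$ and $Y$ respectively. The number of simple curves of length at most $C$ is bounded in terms of $\mathrm{vol}(\Core(\rho))$, see \cite{Brock}, so we may assume that $k$ is too.
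\item {\rm(Sullivan, see \cite{EM})} The components of $\partial\Core(\rho)$ are uniformly bilipschitz to $X$ and $Y$, respecting markings.
\item {\rm(McMullen \cite{McM96})} If the volumes of $\Core(\rho_n)$ are bounded and $\Gamma_{\rho_n}$ converges geometrically to a discrete nonelementary group $\Gamma$, then $\Lambda_{\rho_n}\to\Lambda(\Gamma)$ in the Hausdorff topology. The group $\Gamma$ is geometrically finite, since the unit neighborhood of its convex core has finite volume.
\item {\rm(Sullivan \cite{Sul87}, Bishop--Jones \cite{BJ})} Let $\delta$ be the critical exponent of a discrete group $\Gamma$. Then $\lambda_0=\delta(2-\delta)$ if $\delta\ge1$, and $\lambda_0=1$ otherwise. If $\Gamma$ is nonelementary, then $\dim\Lambda(\Gamma)\ge\delta$ and every conformal density has dimension at least $\delta$. If it is also geometrically finite, then $\dim\Lambda(\Gamma)=\delta$, and a connected limit set with $\delta\le1$ is a round circle.
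\end{enumerate}
\end{theorem}

\section{Holomorphic disks}

We first show that a holomorphic disk on which $h$ is nearly constant is small in the pressure metric.

\begin{lemma}\label{potential}
If $f:\DD\to QF(S)$ is holomorphic, then $w\circ f$ is superharmonic and
$$\PP(f_x,f_x)+\PP(f_y,f_y)\le-2\Delta(w\circ f).$$
Moreover, $|\log w(\rho)-\log w(\rho')|\le2d_T(\rho,\rho')$.
\end{lemma}

\begin{proof}
Length functions are positive and pluriharmonic, so $u_\rho=I(\rho,\cdot)/h(\rho)-\frac12$ is pluriharmonic. We have $J(\rho,\cdot)=1+h\cdot(u_\rho-w)$. Hence $u_\rho\ge w>0$, with equality at $\rho$, and $\PP=h(\rho)\,\mathrm{Hess}(u_\rho-w)$ at $\rho$. Taking the trace along $f$ proves the first claim. Harnack's inequality for $u_\rho$ and $u_{\rho'}$ proves the second.
\end{proof}

\begin{lemma}\label{disk}
Let $f:\DD\to QF(S)$ be holomorphic, and let $\epsilon$ be the oscillation of $w\circ f$ on $\{|z|\le9/10\}$. If $|z|\le1/2$, then
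$$d(f(0),f(z))\le C\min\{|z|^{1/2},\epsilon^{1/3}\}.$$
\end{lemma}

\begin{proof}
Let $\omega=-\Delta(w\circ f)\,dA$. The $\omega$-mass of a disk is bounded by a constant times the oscillation of $w\circ f$ on a concentric disk which is larger by a definite factor. By Lemma \ref{potential}, $w\circ f$ is uniformly Lipschitz on $\{|z|\le9/10\}$. So the part of any disk of radius $r$ which lies in $\{|z|\le1/2\}$ has mass at most $C\min\{r,\epsilon\}$.

Let $B$ be the disk with diameter $[0,z]$. Average the pressure length of the broken path $[0,a]\cup[a,z]$ over $a\in B$. This gives
$$d(f(0),f(z))\le C\int_B\|df\|_\PP\Big(\frac1{|\zeta|}+\frac1{|\zeta-z|}\Big)dA(\zeta).$$
Decompose $B$ into dyadic annuli about each endpoint. By Lemma \ref{potential} and the Cauchy--Schwarz inequality, the right side is at most $C\sum_{j\ge0}\min\{2^{-j}|z|,\epsilon\}^{1/2}$, which gives both bounds.
\end{proof}

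Harnack's inequality gives $\epsilon\le Cw(f(0))$. Therefore, for each $R$,
\begin{equation}\label{cheap}
d(\rho,\rho')\le C_R\,w(\rho)^{1/3}\qquad\text{whenever }d_T(\rho,\rho')\le R.
\end{equation}

\section{Long collars}

A deformation supported deep inside a long collar has little effect on $h$. It is essential that the estimate is uniform over all of $QF(S)$.

\begin{proposition}\label{collar}
Suppose that $\rho=Q(X,Y)$ and that $X$ contains an essential annulus $\mathcal A\cong\{0<\im u<y\}/\ZZ$, with $y$ sufficiently large. Let $v$ be the tangent vector defined by a Beltrami differential $\nu$, with $|\nu|\le1$, supported in the middle third of $\mathcal A$. Then
$$(h-1)^{2/7}\,|dh(v)|\le Cy^{-1/7}.$$
\end{proposition}

\begin{proof}
We may assume that $h>1$, and in this proof we scale $\mu$ so that $|m|=1$. For $\xi,\eta\in\CC$, consider the area form
$$K_{\xi\eta}=\frac{|\xi-\eta|^2}{|z-\xi|^2|z-\eta|^2}\,dA(z).$$
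It is the image of $ds\,d\theta$ on the unit normal bundle of the geodesic $\overline{\xi\eta}$. So $\Xi=\int K_{\xi\eta}\,dm$ descends to a measure of mass $2\pi$ on $X\cup Y$.

If $g\in\Gamma_\rho$ has fixed points $\xi,\eta$, the variational formula for its multiplier gives $|d\ell_g(v)|\le C\int_{\widehat\CC/\langle g\rangle}|\nu|K_{\xi\eta}$. Since $J(\rho,\cdot)$ is critical at $\rho$, we have $dh(v)=-h\,dI(\rho,\cdot)(v)$. Equidistribution of closed geodesics now gives
\begin{equation}\label{dh}
|dh(v)|\le C\,\Xi(E),
\end{equation}
where $E$ is the middle third of $\mathcal A$.

\smallskip\noindent{\em Step 1: coordinates.}
Let $\gamma$ be the core curve of $\mathcal A$. Normalize so that $\rho(\gamma)(z)=e^Lz$, and put $\zeta=(\log z)/L$. Then $\zeta$ ranges over the cylinder $\CC/\tau\ZZ$, where $\tau=\pm2\pi i/L$ and $\im\tau>0$, and $\gamma$ acts by $\zeta\mapsto\zeta+1$. The annulus $\mathcal A$ embeds in the torus $\CC/(\ZZ+\tau\ZZ)$, and we choose the branch of $L$ which makes it homotopic to a horizontal circle. Thus $\im\tau\ge y$ and $|L|\le2\pi/y$. By Koebe's distortion theorem, $\mathcal A$ contains a horizontal annulus of height $y-C$, and $E$ lies at distance at least $y/4$ from the limit set.

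The limit set projects to two closed curves $\Lambda_1,\Lambda_2$ in the torus, which avoid this horizontal annulus. Let $W-1$ be the larger of their vertical extents.

Write $|u|$ for the distance from $u$ to $0$ in the cylinder, and let $s(u)=|2\sinh(Lu/2)/L|$. Then $s(u)\ge\frac2\pi|u|$ always, and $s(u)\le C|u|$ if $|u|\le|\tau|$. Express the conformal density $\mu$ in the coordinate $\zeta$, where it is $\gamma$-invariant. Then
$$dm=\frac{d\mu(a)\,d\mu(b)}{s(a-b)^{2h}}\qquad\text{and}\qquad K_{ab}=\frac{s(a-b)^2}{s(\zeta-a)^2s(\zeta-b)^2}\,dA(\zeta).$$

\smallskip\noindent{\em Step 2: $W\le C/w$.}
Fix a large constant $\kappa$, and let $q(a)\in\HH^3$ be the point at height $\kappa|Le^{La}|$ above $e^{La}$. For large $y$, the distance formula in the upper half-space shows that $2\sinh\frac12\mathrm{dist}(q(a),q(b))$ lies between $s(a-b)/\kappa$ and $2s(a-b)/\kappa$. So all the points $q(a)$ lie deep in the Margulis tube of $\gamma$, where only $\langle\gamma\rangle$ makes identifications. They have injectivity radius at least $c$ in $N_\rho$, and points of the torus at distance at least $1$ give points of $N_\rho$ at distance at least $c$.

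If $a$ is a limit point, then $q(a)$ lies within bounded distance of the geodesic from $a$ to $a+1$. Hence a bounded neighborhood of $\Core(\rho)$ contains at least $W-1$ disjoint embedded balls of definite radius. The claim follows from Theorem \ref{facts}(1).

Lemma \ref{potential} gives $|dh(v)|\le Cw$. This finishes the proof if $W\ge cy$, so we may assume that $W/y$ is small.

\smallskip\noindent{\em Step 3: near pairs.}
Call a pair $(a,b)$ of limit points \emph{near} if $|a-b|\le2W$. All integrals over pairs are taken modulo $\gamma$.

The maximal horizontal annulus in $\Omega^+_\rho/\langle\gamma\rangle$ has one boundary circle touching $\Lambda_1$ and the other touching $\Lambda_2$. Let $R_i$ be the subannulus of height $1$ at a large fixed distance from the circle touching $\Lambda_i$. By the Schwarz lemma, $\gamma$ moves points of $R_i$ a small hyperbolic distance. So $R_i$ embeds in $X$, and $\Xi(R_i)\le2\pi$.

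If $(a,b)$ is near and $a$ lies over $\Lambda_i$, the preimage of $R_i$ contains a unit square within $CW$ of both $a$ and $b$. Its $K_{ab}$-measure is at least $c\,s(a-b)^2W^{-4}$. Therefore
\begin{equation}\label{near}
\int_{\rm near}s(a-b)^2\,dm\le CW^4.
\end{equation}
Any two points of $\Lambda_i$ lift to a near pair, and $s^{2-2h}\ge cW^{-2}$ on near pairs. So the total mass $M$ of $\mu$ on the torus satisfies
\begin{equation}\label{M}
M^2\le CW^6.
\end{equation}

\smallskip\noindent{\em Step 4: a single geodesic.}
Let $G(t)=t^2$ for $t\le1$ and $G(t)=1+\log t$ for $t\ge1$. We claim that the preimage $\widetilde E$ of $E$ in the cylinder satisfies
\begin{equation}\label{single}
K_{ab}(\widetilde E)\le C\,G(s(a-b)/y).
\end{equation}
In the $z$-plane, $\widetilde E$ misses the disks about $\xi=e^{La}$ and $\eta=e^{Lb}$ of radii $r_1=cy|L\xi|$ and $r_2=cy|L\eta|$, where $cy|L|\le1/10$. Put $l=|\xi-\eta|$, so that $l^2/(r_1r_2)=s(a-b)^2/(cy)^2$.

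If $l\le r_1/2$, then $r_1$ and $r_2$ are comparable, and the complement of the first disk has measure at most $Cl^2/r_1^2$. The case $l\le r_2/2$ is the same. Otherwise we use the coordinate $(z-\xi)/(z-\eta)$, in which the complement of the two disks has measure at most
$$2\pi\log\big((1+l/r_1)(1+l/r_2)\big)\le2\pi\log\big(9l^2/(r_1r_2)\big).$$
This proves \eqref{single}.

\smallskip\noindent{\em Step 5: summation.}
By \eqref{near} and \eqref{single}, near pairs contribute at most $CW^4/y^2$ to $\Xi(E)$. The function $t^{-2h}G(t/y)$ is decreasing. So the other pairs contribute at most
$$CM^2\sup_{u\in\CC}\ \sum_{p\in u+\ZZ+\tau\ZZ,\ |p|\ge1}|p|^{-2h}G(|p|/y).$$
A disk of radius $R\ge1$ contains at most $CR(1+R/y)$ such points $p$. Summing dyadically, the terms with $|p|\le y$ total at most $C/y$. The rest total at most
$$Cy^{1-2h}\sum_{j\ge0}(1+j)4^{-j(h-1)}\le\frac{C}{y(h-1)^2}.$$
Combining this with \eqref{dh}, \eqref{M} and Step 2, we obtain
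$$|dh(v)|\le C\min\Big\{w,\ \frac1{w^6y(h-1)^2}\Big\}\le C\big(y(h-1)^2\big)^{-1/7}.\qedhere$$
\end{proof}

\begin{theorem}\label{extension}
The maps $Q:\T\times\T\to(QF(S),d)$ and $h\circ Q$ are uniformly continuous for the Weil--Petersson metric. They therefore extend to $\Phi:\Qb\to\QFh$ and $h:\Qb\to[1,2)$.
\end{theorem}

\begin{proof}
Suppose that $\dwp(X_n,X_n')\to0$, and let $Y_n$ be arbitrary. It suffices to show, along a subsequence, that the pressure distance and the difference in $h$ between $Q(X_n,Y_n)$ and $Q(X_n',Y_n)$ tend to zero. After changing markings, $X_n$ and $X'_n$ converge to some $X_0\in\Tb$. Write $X_n=F(s,z)$ and $X_n'=F(s',z')$ in plumbing coordinates.

Let $\im z_i=y$, and vary $z_i$ over the disk of radius $y/2$ about its present value. The derivative with respect to the rescaled parameter is represented by a bounded Beltrami differential in the middle third of the $i^{\rm th}$ cylinder. By Proposition \ref{collar}, $(h-1)^{9/7}$ oscillates by at most $Cy^{-1/7}$ on this disk, so $h$ oscillates by at most $Cy^{-1/9}$. By Lemma \ref{disk}, multiplying $y$ by any factor in $[1,5/4]$ costs at most $Cy^{-1/27}$.

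Summing geometric series, we may raise all the imaginary parts of $z$ and $z'$ to any large common value, at a total cost and a total change in $h$ which tend to zero with $n$. Choose this value so large that the new $z$ and $z'$ are hyperbolically close. Since $s,s'\to0$, the Schwarz lemma shows that the resulting surfaces are Teichm\"uller close. Lemmas \ref{potential} and \ref{disk} finish the proof. The extension of $h$ stays below $2$ by Theorem \ref{facts}(2).
\end{proof}

A \emph{disk in $\Qb$} is a family obtained by deforming one coordinate of a point of $\Qb$ by $z\nu$, where $z\in\DD$ and $\nu$ is a Beltrami differential with $|\nu|\le1$. Open the nodes by plumbing and restrict $\nu$. This exhibits the family as a pointwise limit of holomorphic or antiholomorphic disks in $QF(S)$. Along them $h$ converges locally uniformly, by Lemma \ref{potential}. Hence \emph{Lemma \ref{disk} holds for the $\Phi$-images of disks in $\Qb$.}

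\section{Convex cores of large volume}

We now show that all sequences with $h\to2$ have the same limit. Inequality \eqref{cheap} is too weak to give paths of finite length to infinity, so we average over the rays in a Teichm\"uller disk. The test function in the next lemma is of a familiar kind, compare \cite{BGH}.

\begin{lemma}\label{wide}
If $L=d_{\mathcal C}(X,Y)+2$, then $w(Q(X,Y))\le C(\log L)^2/L^2$.
\end{lemma}

\begin{proof}
We may assume that $L$ is large and, by Theorem \ref{facts}(1), that the core has volume at most $L^2$. Its boundary components are at distance $L'\ge cL$. Let $r$ be the distance from the top component, and let $\beta=4(\log L)/L'$. On the core, set
$$\psi=\max\{e^{-\beta|r-L'/2|}-e^{-\beta L'/2},\,0\}.$$
This vanishes on the boundary, and we extend it by zero. The level set $\{r=L'/2\}$ separates the ends of $N_\rho$, so it meets the thick part, which is connected. Thus $\int\psi^2\ge c$. Since $|\nabla\psi|\le\beta(\psi+L^{-2})$ on the core, the Rayleigh quotient of $\psi$ is at most $C\beta^2$.
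\end{proof}

A square-tiled structure with one singular point makes $S$ an orbifold cover of a torus with one cone point. Lifting complex structures gives a holomorphic map $\iota:\DD\to\T$. Let $X_\theta(t)=\iota(\tanh(t/2)e^{i\theta})$, and write $\mathbb E$ for the average over $\theta$.

\begin{lemma}\label{random}
For all $Y\in\T$ and $t\ge1$, we have $\mathbb E\,w(Q(X_\theta(t),Y))\le Ct^{-3/2}$.
\end{lemma}

\begin{proof}
Curves on the torus are primitive vectors $n\in\ZZ^2$, up to sign, and they are the vertices of the Farey graph. We first show that $\sum|n|^{-3/2}\le C^{r+1}$ over any ball of radius $r$ in this graph.

The neighbors of $n$ are the vectors $n_0+jn$, $j\in\ZZ$. At most two of them have norm at most $|n|$, and if there are two then they are adjacent. So along a Farey geodesic the norm first decreases and then never decreases again. There are at most $2^{r+1}$ possibilities for the decreasing part, each ending at a vertex of weight $|n|^{-3/2}\le1$. The neighbors of $n$ with norm at least $|n|$ have total weight at most $C|n|^{-3/2}$. The bound follows.

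The torus below $X_\theta(t)$ is given by the lattice $a_tk\ZZ^2$, where $a_t=\mathrm{diag}(e^{t/2},e^{-t/2})$ and $k$ is a uniformly distributed rotation. Some primitive $n$ has $|a_tkn|\le2$, and its lifts have bounded length on $X_\theta(t)$. For a given $n$, this inequality forces $|n|\le2e^{t/2}$, and its probability is at most $Ce^{-t/2}|n|^{-1}\le Ce^{-t/4}|n|^{-3/2}$.

By Rafi and Schleimer \cite{RS}, lifting curves embeds the Farey graph quasi-isometrically in the curve complex of $S$. So the vertices whose lifts lie within $\delta t+C$ of the bounded curves of $Y$ are contained in a ball of radius $C(\delta t+1)$. For a small fixed $\delta>0$, it follows that $d_{\mathcal C}(X_\theta(t),Y)\le\delta t$ has probability at most $Ce^{-t/8}$. Now apply Lemma \ref{wide}.
\end{proof}

\begin{theorem}\label{star}
There is a point $*\in\QFh$, fixed by $\Mod(S)$, such that $d(\rho_n,*)\to0$ whenever $h(\rho_n)\to2$. The function $d(\cdot,*)$ is bounded.
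\end{theorem}

\begin{proof}
Let $X_0=\iota(0)$, fix $Y$, and put $w_0=w(Q(X_0,Y))$. By superharmonicity, the mean $M(t)$ in Lemma \ref{random} is at most $w_0$. Let $\omega=-\Delta w\,dA$ on the disk $Q(\iota(\cdot),Y)$. Since $w>0$, Jensen's formula gives
$$\int_{|z|\ge\tanh(t/2)}\log\frac1{|z|}\,d\omega\le2\pi M(t).$$
Together with Lemma \ref{potential}, this shows that for $t\ge1$ the integral over $[t,\infty)$ of the squared pressure speed of the ray $Q(X_\theta(\cdot),Y)$ has mean at most $CM(t)$. So the length of the ray on $[t,2t]$ has mean at most
$$C(tM(t))^{1/2}\le C\min\{tw_0,t^{-1/2}\}^{1/2}.$$
Sum over $t=2^j$, and use \eqref{cheap} on $[0,1]$. We find that almost every ray has a limit $e(\theta,Y)\in\QFh$, and that
\begin{equation}\label{end}
\mathbb E\,d\big(Q(X_0,Y),e(\theta,Y)\big)\le Cw_0^{1/6}.
\end{equation}

Almost every ray has $\liminf w=0$. So \eqref{cheap} shows that, for any $Y$ and $Y'$, we have $e(\theta,Y)=e(\theta,Y')$ for almost every $\theta$. Applying \eqref{end} to a sequence $Y_n$ with $w(Q(X_0,Y_n))\to0$, we see that $e(\theta,Y)$ is almost surely equal to a single point $*$. If $\phi\in\Mod(S)$, then $Q(\phi X_0,Y_n)\to\phi(*)$, and \eqref{cheap} shows that $\phi(*)=*$. Therefore
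$$d(Q(X,Y),*)\le C_K\,w(Q(X,Y))^{1/6}$$
whenever $X$ lies in the $\Mod(S)$-orbit of a compact set $K\subset\T$.

For each $\delta>0$ there is a compact $K$ whose orbit is $\delta$-dense in the Weil--Petersson metric. By Theorem \ref{extension}, moving $X$ into this orbit has a cost which is uniformly small with $\delta$. By Theorem \ref{facts}(2), it preserves the condition $h\to2$. Both claims follow.
\end{proof}

\section{Geometric limits}

We pass to subsequences freely from now on. Given base points $o_n\in\HH^3$ for $\rho_n$, we always conjugate so that $o_n$ is the origin. The base points are \emph{admissible} if $\Gamma_{\rho_n}$ converges geometrically to a discrete nonelementary group $\Gamma$. They are \emph{bent} if, in addition, some element of $\Gamma$ has nonreal squared trace. This is equivalent to saying that $\Lambda(\Gamma)$ does not lie in a circle.

A point $o$ is \emph{$K$-heavy} if the injectivity radius at $o$ is at least $1/K$ and $\|\varphi\|_2\le K\varphi(o)$. A sequence of base points is \emph{heavy} if its terms are $K$-heavy for a single $K$. By Harnack's inequality, heaviness persists if the base points are moved a bounded distance in $N_{\rho_n}$.

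\begin{lemma}\label{heavy}
Every $\rho\in\K_\epsilon$ has a $K$-heavy point, where $K$ depends only on $\epsilon$ and $S$. If $\rho_n\in\K_\epsilon$ and $h(\rho_n)\to t$, then heavy base points are bent, and $\dim\Lambda(\Gamma)\ge t$.
\end{lemma}

\begin{proof}
Normalize so that $\|\varphi\|_2=1$. For large $R$, choose functions with $\chi_0^2+\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_i|\le C/R$, as follows. The function $\chi_1$ is supported at distance at least $R$ from the core, $\chi_2$ is supported in Margulis tubes, and $\chi_0$ is supported within $2R$ of both the core and the thick part.

Functions supported in tubes have Rayleigh quotient at least $1$, since $\lambda_0=1$ for cyclic groups. The distance $r$ to the core satisfies $\Delta r\ge2\tanh r$, so $\chi_1\varphi$ has Rayleigh quotient at least $\tanh^2R$. Setting $a=\|\chi_0\varphi\|_2^2$, integration by parts gives
$$\lambda_0+\frac C{R^2}\ge\sum_i\int|\nabla(\chi_i\varphi)|^2\ge\lambda_0a+(1-a)\tanh^2R.$$
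Since $\lambda_0\le1-\epsilon^2$, we can choose $R$, depending on $\epsilon$, so that $a\ge1/2$. The support of $\chi_0$ has bounded volume and injectivity radius bounded below. So it contains a $K$-heavy point.

At heavy base points, the groups converge to a discrete group $\Gamma$. The eigenfunctions converge to a positive eigenfunction on $\HH^3/\Gamma$, which lies in $L^2$ by Fatou's lemma. Hence $\lambda_0(\Gamma)\le t(2-t)<1$. So $\Gamma$ is nonelementary, and Theorem \ref{facts}(7) gives $\dim\Lambda(\Gamma)\ge t>1$.
\end{proof}

Now let $\rho_n=Q(X_n,Y_n)$ be a sequence with $h\le2-\epsilon$. Modulo $\Mod(S)$, the surfaces $X_n$ converge to a noded surface. We call the corresponding subsurfaces the \emph{limit components} of $X_n$, and we define those of $Y_n$ in the same way. Let $\sigma_n$ be the multicurve whose lengths tend to zero on both $X_n$ and $Y_n$. The components of $S-\sigma_n$ are the \emph{pieces} of the sequence.

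Admissible base points \emph{see} a limit component $E$ of $X_n$ if there are Riemann maps $f_n:\DD\to\Omega^+_{\rho_n}$, with $f_n(0)$ lying over the thick part of $E$, which converge to a univalent map $f$. The same definition applies to $Y_n$. By Carath\'eodory's theorem and Theorem \ref{facts}(6), $f(\DD)$ is then a component of $\widehat\CC-\Lambda(\Gamma)$. The restriction of $\rho_n$ to a suitable conjugate of $\pi_1(E)$ converges to the Fuchsian group of $E$, conjugated by $f$. By Koebe's theorem, every limit component is seen by some admissible base points.

\begin{lemma}\label{attached}
Any admissible base points are \emph{attached} to a piece $A$, in the sense that they see all limit components of $X_n$ and $Y_n$ contained in $A$. Base points attached to the same piece are at bounded distance in $N_{\rho_n}$.

If $A$ is independent of $n$ and the restrictions of $(X_n,Y_n)$ to $A$ converge to a point $\rho_A\in QF(A)$, then $\Lambda(\Gamma)$ is the limit set of $\rho_A$. In particular, base points attached to a pair of pants are not bent.
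\end{lemma}

\begin{proof}
By the Margulis lemma, the set of points at which two noncommuting elements have bounded displacement has bounded diameter. Let $P\subset S$ be a pair of pants whose boundary curves have bounded length in $N_{\rho_n}$. Then $\rho_n|_{\pi_1(P)}$ has bounded character, so its standard generators have bounded displacement at some point $o(P)\in N_{\rho_n}$, which is unique up to bounded error.

Take $P_0,\ldots,P_k$ from Theorem \ref{facts}(4), with $k$ bounded. By the collar lemma, $P_0$ and $P_k$ contain the curves pinched on $X_n$ and $Y_n$ respectively. If a pair of pants $P$ of $P_0$ or $P_k$ lies in a limit component $E$ on the corresponding side, then $o(P)$ is at bounded distance from any base points that see $E$.

An elementary move is supported on a one-holed torus or four-holed sphere $F$. The traces of $\partial F$ and of the two curves exchanged are bounded. The Fricke relation is monic in the remaining trace coordinate, so the character of $\rho_n|_{\pi_1(F)}$ is bounded. Hence the points $o(P)$, for the pants $P\subset F$ before and after the move, are at bounded distance from one another.

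Form a graph whose vertices are the pants occurring in $P_0,\ldots,P_k$, joining two of them if they lie in the support of a common move. Fix a component of the graph. The union of its pants belonging to $P_i$ is independent of $i$, and the frontier of this union consists of curves which are never moved. A curve $\gamma$ which is never moved lies in both $P_0$ and $P_k$. If $\gamma\notin\sigma_n$, then on at least one of $X_n$ and $Y_n$ the pants adjacent to $\gamma$ lie in the same limit component. It follows that all pants of $P_0$ and $P_k$ in a given piece have their points $o(P)$ at bounded distance from one another.

Admissible base points have injectivity radius bounded below and lie at bounded distance from the core. By the volume bound, each component of the thick part of the core has bounded diameter. Each meets $\partial\Core$, because the thick part of $N_{\rho_n}$ is connected and unbounded. By Theorem \ref{facts}(5), the base points therefore lie at bounded distance from some $o(P)$ with $P$ in $P_0$ or $P_k$. This proves the first two claims.

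In the last case, Riemann maps for the two sides which are adapted to the same copy of $\pi_1(A)$ converge at base points a bounded distance apart. So the limit of $\rho_n|_{\pi_1(A)}$ has two disjoint invariant domains, both missing $\Lambda(\Gamma)$, whose quotients are the two finite area limit surfaces. By Maskit \cite{Maskit}, this limit is $\rho_A$, and the two domains fill the complement of its limit set.
\end{proof}

\begin{proposition}\label{max}
Hausdorff dimension extends continuously from $QF(A)$ to a function $h_A$ on $\Qb(A)$, and $h=\max_Ah_A$ on each closed stratum $\prod_A\Qb(A)$. If $A$ is a pair of pants then $h_A=1$. Otherwise $\sup h_A=2$.
\end{proposition}

\begin{proof}
Let $\rho_n\to p=(\rho_A)\in\prod_AQF(A)$. At base points attached to $A$, a limit of Patterson--Sullivan measures is a conformal density for $\rho_A$ of dimension $h(p)$. So $h(p)\ge h(\rho_A)\ge1$. If $h(p)>1$, choose heavy base points. They are attached to some $A$, and Lemmas \ref{heavy} and \ref{attached} give $h(\rho_A)\ge h(p)$.

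Now define $h_A$ by restricting $h$, with the other factors held at Fuchsian points. The formula extends by density. The last claim follows from Theorem \ref{facts}(2), since $\T(A)$ has infinite Weil--Petersson diameter when $A$ is a domain.
\end{proof}

\begin{proposition}\label{one}
If $h(Q(X_n,Y_n))\to1$, then $\dwp(X_n,Y_n)\to0$.
\end{proposition}

\begin{proof}
Change markings so that $X_n$ converges in $\Tb$, and take base points which see a limit component $E$ of $X_n$. The group $\Gamma$ has a conformal density of dimension $1$, and $\Lambda(\Gamma)$ is a Hausdorff limit of connected sets. So $\Lambda(\Gamma)$ is a round circle. By Lemma \ref{attached}, the base points also see a limit component of $Y_n$. Hence $\Omega^+_{\rho_n}$ and $\Omega^-_{\rho_n}$ converge to the two complementary disks. The Fuchsian groups of $X_n$ and $Y_n$ therefore have the same limit on $\pi_1(E)$. Since this holds for every $E$, the two sequences have the same limit in $\Tb$.
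\end{proof}

\section{Lower bounds for the pressure form}

Let $v$ be tangent to a smooth path of representations $\rho_t$ with $\rho_0=\rho$. For $\xi\in\Lambda_\rho$, let $\xi_t$ be the corresponding point of $\Lambda_{\rho_t}$. A dot denotes the derivative at $t=0$. Define
$$k(\xi,\eta)=\frac d{dt}\Big|_{t=0}h(\rho_t)\log D(\xi_t,\eta_t).$$
The following inequality is the source of all our lower bounds.

\begin{lemma}\label{key}
Suppose that $\rho\in\K_\epsilon$ and that the origin is $K$-heavy. Let $\chi$ be a $K$-Lipschitz function on $S^2\times S^2$ which vanishes where $|\xi-\eta|<1/K$. Suppose that $\int\chi(\xi,\cdot)\,d\mu=\int\chi(\cdot,\xi)\,d\mu=0$ for all $\xi\in\Lambda_\rho$. Then
$$\Big|\iint\chi\,k\,d\mu\,d\mu\Big|\le C(\epsilon,K)\sqrt{\PP(v,v)}.$$
\end{lemma}

\begin{proof}
Use coordinates $(\xi,\eta,s)$ on $T^1\HH^3$, with $s=0$ at the point nearest the origin. Fix a bump function $\beta\ge0$ on $\mathbb R$ with integral $1$. Let $g$ be the function on the nonwandering set whose lift is the sum of the $\Gamma_\rho$-translates of $D^h\chi(\xi,\eta)\beta(s)$.

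Let $S_T$ denote integration along the flow for time $T$. Let $\Cov_T(F,F')$ be the mean of $\frac1TS_TF\cdot S_TF'$ for the normalized Bowen--Margulis measure. Using flow invariance and unfolding $g$, we get
\begin{equation}\label{unfold}
|m|\,\Cov_T(F,g)=\iiint\chi(\xi,\eta)\beta(s)\Big[\frac1T\int_0^T\!\!\int_{s-r}^{s+r}F(\xi,\eta,s')\,ds'\,dr\Big]ds\,d\mu\,d\mu.
\end{equation}

\smallskip\noindent{\em Step 1: the covariance.}
Choose a smooth family of $(\rho,\rho_t)$-equivariant maps $H_t$ of $\HH^3$, with $H_0=\mathrm{id}$. Put $b(q,\eta)=\frac d{dt}\big|_0\,h(\rho_t)B_{\eta_t}(H_tq)$. The differential of $b(\cdot,\eta)$ is $\Gamma_\rho$-equivariant, so it is bounded near the convex hull.

Along the geodesic $q_s$ from $\xi$ to $\eta$, set $f=-\frac d{ds}b(q_s,\eta)$. This is an invariant H\"older function with periods $\frac d{dt}\big|_0h(\rho_t)\ell_{\rho_t}(\gamma)$. So $f$ has mean zero, and $\Cov_T(f,f)\to h\,\PP(v,v)$.

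The last term of \eqref{buse} vanishes to second order on the geodesic, so $b(q_s,\xi)+b(q_s,\eta)=k(\xi,\eta)-\dot h\log4$. Therefore
$$\int_{s-r}^{s+r}f\,ds'=k(\xi,\eta)-\dot h\log4-b(q_{s-r},\xi)-b(q_{s+r},\eta).$$
After a bounded shift of time, $q_{s+r}$ is asymptotic to the ray $p_r$ from the origin to $\eta$. So the averages over $0\le r\le T$ of $b(q_{s+r},\eta)$ and of $b(p_r,\eta)$ differ by $o(1)+O(|b(q_T,\eta)|/T)$. This error is bounded, and it tends to zero almost everywhere by the ergodic theorem, since $f$ has mean zero. The second average depends only on $\eta$, so it is annihilated by $\chi$. The term involving $\xi$ is handled in the same way. Thus \eqref{unfold} gives
\begin{equation}\label{cov}
\lim_{T\to\infty}|m|\,\Cov_T(f,g)=\iint\chi\,k\,d\mu\,d\mu.
\end{equation}

\smallskip\noindent{\em Step 2: the variance of $g$.}
For $\gamma\in\Gamma_\rho$, let $|\gamma|=\mathrm{dist}(o,\gamma o)$ and
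$$c_\gamma=\iint\chi(\xi,\eta)\,(D^h\chi)(\gamma^{-1}\xi,\gamma^{-1}\eta)\,d\mu\,d\mu.$$
Take $F=g$ in \eqref{unfold}. The $\gamma$-translate appears with weight $\max\{1-|\gamma|/T,0\}+O(1/T)$, and it does not appear if $|\gamma|>T+C$. The orbit of $o$ is uniformly separated, so at most $CT$ translates contribute along any one geodesic. Hence, for $T\ge1$,
$$|m|\,\Cov_T(g,g)\le C+\sum_\gamma|c_\gamma|.$$

Suppose that $|\gamma|$ is large. Let $\gamma^+\in S^2$ be the direction of $\gamma o$, and let $V$ be the complement of the ball of radius $1/(2K)$ about $\gamma^+$. On $V$ we have $|(\gamma^{-1})'|\le Ce^{-|\gamma|}$. The integrand of $c_\gamma$ therefore vanishes unless exactly one of $\xi$ and $\eta$ lies in $V$. So $c_\gamma$ is the sum of the integrals over $\{\xi\in V\}$ and $\{\eta\in V\}$. Substituting $\eta=\gamma\eta'$ turns the first into
$$\int_V|(\gamma^{-1})'(\xi)|^h\int(D^h\chi)(\xi,\gamma\eta')\,\chi(\gamma^{-1}\xi,\eta')\,d\mu(\eta')\,d\mu(\xi).$$
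Where the last factor is nonzero, $\eta'$ is at a definite distance from the direction of $\gamma^{-1}o$, so $|\gamma\eta'-\gamma^+|\le Ce^{-|\gamma|}$. Replacing $\gamma\eta'$ by $\gamma^+$ thus changes the inner integral by at most $Ce^{-|\gamma|}$, and it makes that integral zero. The second integral is treated symmetrically.

We conclude that $|c_\gamma|\le Ce^{-(h+1)|\gamma|}$. The orbit is uniformly separated and $h+1\ge2+\epsilon$, so $\sum|c_\gamma|\le C$. By \eqref{cov} and the Cauchy--Schwarz inequality,
$$\Big(\iint\chi\,k\,d\mu\,d\mu\Big)^2\le C\,|m|\,\PP(v,v).$$
Finally, $|m|\le C$ by \eqref{mass} and heaviness.
\end{proof}

We convert these averages into control of the group by means of identities among finitely many points.

\begin{lemma}\label{control}
Suppose that $\rho_n\in\K_\epsilon$ have heavy base points, and that $\rho_n(g_n^l)\to A_l$ for $1\le l\le r$. Let $\Psi$ be a smooth conjugation invariant function near $(A_1,\ldots,A_r)$, regarded as a function on $QF(S)$ by evaluating it on the images of $g^1_n,\ldots,g_n^r$. Then there is $C$ such that, for all large $n$ and all $v\in T_{\rho_n}QF(S)$,
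$$|dh(v)|+|d\Psi(v)|\le C\sqrt{\PP(v,v)}.$$
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence. So assume that the groups converge to $\Gamma$ and that the measures $\mu_n$ converge weakly. The support of the limit measure contains $\Lambda(\Gamma)$, which does not lie in a circle.

\smallskip\noindent{\em Averaging.}
Let $z=(z_1,\ldots,z_p)$ range over a small neighborhood of a tuple $z^0\in\Lambda(\Gamma)^p$, and let $\beta(z)\ge0$ be a bump function at $z^0$. Then $\int\beta\,d\mu_n^p\ge c$ for large $n$. Let $(\zeta_i)$ be a finite list of points, each of the form $z_j$ or $\rho_n(g_n^l)z_j$.

Suppose that $\omega_{ij}(z)$ is a symmetric matrix with zero row sums, bounded in $C^1$ independently of $n$. Suppose also that $\omega_{ij}$ vanishes unless $\zeta_i$ and $\zeta_j$ depend on different variables and stay a definite distance apart. Then
\begin{equation}\label{average}
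\Big|\int\sum_{i,j}\omega_{ij}\,k(\zeta_i,\zeta_j)\,\beta\,d\mu_n^p\Big|\le C\sqrt{\PP(v,v)}.
\end{equation}
To see this, push $\omega_{ij}\beta\,d\mu_n^p$ forward by $(\zeta_i,\zeta_j)$ and sum over $i$ and $j$. By conformality of $\mu_n$, the result is $\chi\,d\mu_n\,d\mu_n$, where $\chi$ is uniformly Lipschitz and vanishes near the diagonal. Its marginals vanish because the row sums do. So Lemma \ref{key} applies.

\smallskip\noindent{\em The dimension.}
Take five distinct points $z_i\in S^2\subset\mathbb R^3$, the first four not on a circle. There is a nonzero vector $x(z)\in\mathbb R^5$, depending smoothly on $z$, with $\sum x_i=0$ and $\sum x_iz_i=0$. Write $D_{ij}=D(z_i,z_j)=2-2z_i\cdot z_j$, and put $\omega_{ij}=x_ix_jD_{ij}$. The row sums vanish, and $\sum x_ix_j\dot D_{ij}=0$ for every motion of the points. Hence
$$\sum_{i\ne j}\omega_{ij}\,k(z_i,z_j)=dh(v)\sum_{i\ne j}x_ix_jD_{ij}\log D_{ij}.$$
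The last sum is strictly positive. Indeed, the thin plate kernel $|z-z'|^2\log|z-z'|$ is strictly positive definite on finitely supported measures which annihilate affine functions, see Micchelli \cite{Mic}. So \eqref{average} bounds $dh(v)$.

\smallskip\noindent{\em The function $\Psi$.}
Take reference points $z_1,\ldots,z_4$ not on a circle, three further points $z_5,z_6,z_7$, and the images of these three under each $\rho_n(g_n^l)$. Choose $z^0$ so that, in the limit, no other point of this list $(\zeta_i)$ coincides with a reference point. A M\"obius map is determined by its values at three points. So $\Psi$ is a smooth M\"obius invariant function of the configuration $(\zeta_i)$.

Consider the linear map which takes a velocity $(\dot\zeta_i)$ and real numbers $(a_i)$ to
$$\Big(\dot D_{ij}/D_{ij}-a_i-a_j\Big),\qquad D_{ij}=D(\zeta_i,\zeta_j),$$
where $\{i,j\}$ runs over the pairs containing a reference point. We claim that its kernel consists of the infinitesimal M\"obius motions. Represent $\zeta_i$ by the null vector $(1,\zeta_i)$ in Minkowski space. For an element of the kernel, we can rescale these vectors so that all the relevant Lorentz products have derivative zero. The four reference vectors form a basis, so they move by an element of $\mathfrak{so}(3,1)$. After subtracting this motion, every other vector has velocity orthogonal to a basis, and so is stationary.

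The linear map therefore has constant rank, and $d\Psi$ vanishes on its kernel. Hence
$$d\Psi=\sum\omega_{ij}\big(\dot D_{ij}/D_{ij}-a_i-a_j\big)$$
for smooth symmetric coefficients $\omega_{ij}$. The left side does not involve the $a_i$, so the row sums vanish. Along our deformation this reads
$$h\,d\Psi(v)=\sum\omega_{ij}\big(k(\zeta_i,\zeta_j)-dh(v)\log D_{ij}\big).$$
The left side is independent of $z$, so \eqref{average} and the bound on $dh(v)$ complete the proof.
\end{proof}

\begin{corollary}\label{hcont}
The function $h$ is uniformly continuous on $(QF(S),d)$, and so extends to $\QFh$.
\end{corollary}

\begin{proof}
By Lemmas \ref{heavy} and \ref{control}, $|dh|\le C_\epsilon\sqrt\PP$ on $\K_\epsilon$. A path along which $h$ changes by $3\epsilon$ has a subpath in $\K_\epsilon$ along which $h$ changes by $\epsilon$.
\end{proof}

We can now show that the pressure metric has no shortcuts away from $Z$.

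\begin{proposition}\label{separate}
Given $\epsilon,\delta>0$, there is $\eta>0$ with the following property. If a path in $\K_\epsilon$ stays at Weil--Petersson distance at least $\epsilon$ from $Z$ and has pressure length less than $\eta$, then its Weil--Petersson diameter is less than $\delta$.
\end{proposition}

\begin{proof}
First consider any sequence in $\K_\epsilon$ which stays $\epsilon$ away from $Z$. By Lemmas \ref{heavy} and \ref{attached}, heavy base points are attached to a piece $A$ which is a domain. Pinching $\sigma_n$ moves the sequence by a distance tending to zero, so it does not produce a point of $Z$. Hence all other pieces are pairs of pants, and every curve of $\sigma_n$ borders $A$. Bent base points must then be attached to $A$. So \emph{along such a sequence, bent base points are heavy.}

Now let $\rho_{n,t}$, $0\le t\le1$, be paths as in the statement whose lengths tend to zero. We must show that $\dwp(\rho_{n,0},\rho_{n,1})\to0$ along a subsequence.

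Choose heavy base points for $\rho_{n,0}$, with geometric limit $\Gamma$. Choose $a_n,b_n\in\pi_1(S)$ whose images converge to loxodromic elements with no common fixed point, the first having nonreal squared trace. Normalize the paths so that the fixed points of $\rho_{n,t}(a_n)$ and the attracting fixed point of $\rho_{n,t}(b_n)$ are independent of $n$ and $t$.

Suppose that $\rho_{n,0}(g_n)$ converges. Fix a small compact neighborhood $V$ of the limit of the triples $\rho_{n,0}(a_n,b_n,g_n)$. For any sequence of times at which the triple lies in $V$, the origin is a bent, hence heavy, sequence of base points. Local coordinates of the normalized triple are smooth conjugation invariant functions of the triple. So Lemma \ref{control} shows that, while the triple lies in $V$, its speed is at most a uniform multiple of the pressure speed. For large $n$ it therefore never leaves $V$, and $\rho_{n,t}(g_n)\to\lim\rho_{n,0}(g_n)$ uniformly in $t$.

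The same argument can be started at any times $t_n$ for which $\rho_{n,t_n}(g_n)$ converges. Hence $\Gamma_{\rho_{n,t_n}}\to\Gamma$ for every choice of $t_n$. By Theorem \ref{facts}(6), the limit sets converge to $\Lambda(\Gamma)$ uniformly in $t$.

Write $\rho_{n,t}=Q(X_{n,t},Y_{n,t})$, and change markings so that $X_{n,0}\to X_\infty\in\Tb$. Let $E\subset A$ be a limit component, seen by Riemann maps converging to $f$. For large $n$ the point $f(0)$ never meets the limit set of $\rho_{n,t}$, so it lies in $\Omega^+_{\rho_{n,1}}$. By Carath\'eodory's theorem, suitably normalized Riemann maps of $\Omega^+_{\rho_{n,1}}$ also converge to $f$.

The representations $\rho_{n,0}$ and $\rho_{n,1}$ have the same limit on the corresponding copy of $\pi_1(E)$. So the length on $X_{n,1}$ of each curve in $E$ converges to its length on $X_\infty$, and the lengths of the curves of $\partial E$ tend to zero. The remaining limit components are pairs of pants whose boundary curves border $A$. Hence $X_{n,1}\to X_\infty$. The same argument applies to the second coordinate.
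\end{proof}

\section{The tree}

We say that $p\in\Qb$ \emph{splits off} a domain $A$ if the boundary curves of $A$ are nodes of both coordinates. We then write $p=(a,a')\in\Qb(A)\times\Qb(A')$, where $A'$ is the union of the other components of $S-\partial A$. By Proposition \ref{max}, $h(p)=\max\{h_A(a),h_{A'}(a')\}$. A \emph{partner} of $A$ at $p$ is a domain, disjoint from $A$, which $p$ also splits off.

Every $p\in Z^*$ has a piece $E$ which is a domain. Each domain split off by $p$ either contains $E$ or is disjoint from it. So if $A$ and $B$ are partners, at least one of them is a partner of $E$.

\begin{lemma}\label{free}
If $h_A(a)=u$, then $\Phi(a,\cdot)$ is constant on the closure of each path component of $\{h_{A'}<u\}$.
\end{lemma}

\begin{proof}
The function $h(a,\cdot)$ is constant on $\{h_{A'}<u\}$. By Lemma \ref{disk}, applied to disks in $\Qb$, the map $\Phi(a,\cdot)$ is locally constant on the part of this set which lies in $QF(A')$. Every ball in $\Qb(A')$ meets $QF(A')$ in a connected dense set. The lemma follows by continuity.
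\end{proof}

Suppose that $p\in Z^*$ and $h(p)<u<2$, and let $A$ be a domain with a partner at $p$. We \emph{raise $A$ to level $u$} by moving the coordinate in $\Qb(A)$ along any path until $h_A$ first equals $u$. Let $R_u(p)$ be the image of the resulting point under $\Phi$.

\begin{lemma}\label{raise}
The point $R_u(p)$ depends only on the path component of $p$ in $Z^*\cap\{h<u\}$.
\end{lemma}

\begin{proof}
Let $A$ and $B$ be partners. By Lemma \ref{free}, raising $A$ gives the same image as raising both $A$ and $B$, and so does raising $B$. So the result does not depend on the paths used, and it is the same for $A$ and $B$. Comparing with a piece $E$ as above, we see that it does not depend on $A$.

If $p'\in Z^*$ is close to $p$, then the two points lie in a common closed stratum which splits off a pair of partners $A,B$. Join them by a short path in this stratum, along which $h<u$. We may raise $A$ at $p'$ by first following the $A$-coordinate of this path back to $p$. Lemma \ref{free} then gives $R_u(p')=R_u(p)$. So $R_u$ is locally constant.
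\end{proof}

\begin{lemma}\label{modulus}
Given $\epsilon,\eta>0$, there is $\delta>0$ such that $d(\Phi(p),R_u(p))<\eta$ whenever $p\in Z^*$ and $h(p)<u<\min\{h(p)+\delta,2-\epsilon\}$.
\end{lemma}

\begin{proof}
Choose a piece $E$ which is a domain and has $h_E=h(p)$, and a partner $B$ of $E$. We raise $B$, so $h\ge h(p)$ throughout.

First move the $B$-coordinate a small Weil--Petersson distance to a point $(X_B,Y_B)\in QF(B)$, with $X_B$ in the $\Mod(B)$-orbit of a compact set depending only on $\eta$. By Theorem \ref{extension}, we can arrange that $\Phi$ moves less than $\eta/2$ along the way. If $h$ reaches $u$, we are done.

Otherwise, fix two points of $\T(B)$ which are very far apart in the Weil--Petersson metric, and translate them by the mapping class just used. One of them is far from $Y_B$, and both are at bounded Teichm\"uller distance from $X_B$. By Theorem \ref{facts}(2), there is a disk $f$ in $\Qb$, starting at the current point and changing only $X_B$, on which $h$ exceeds $2-\epsilon$ somewhere in $\{|z|\le r\}$. Here $r<1$ depends only on $\epsilon$ and $\eta$.

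Let $z_1$ be a point of least modulus with $h(f(z_1))=u$. Then $\Phi f(z_1)=R_u(p)$, and $h$ oscillates by at most $\delta$ on $\{|z|<|z_1|\}$. For small $\kappa>0$, Lemma \ref{disk} gives
$$d\big(\Phi f(0),\Phi f((1-\kappa)z_1)\big)\le C_\kappa\delta^{1/3},\qquad d\big(\Phi f((1-\kappa)z_1),\Phi f(z_1)\big)\le C_r\kappa^{1/2}.$$
Choose $\kappa$, and then $\delta$, so that the sum is less than $\eta/2$.
\end{proof}

\begin{lemma}\label{chain}
Given $\epsilon,\delta>0$, there is $\eta>0$ with the following property. If $p,p'\in Z$, $h(p)\in[1+\epsilon,2-\epsilon]$ and $d(\Phi(p),\Phi(p'))<\eta$, then $p$ and $p'$ are joined by a path in $Z$ along which $|h-h(p)|<\delta$.
\end{lemma}

\begin{proof}
Join points of $QF(S)$ very near $p$ and $p'$ by a path of pressure length less than $2\eta$. If $\eta$ is small, then $h$ is nearly constant on the path, by Corollary \ref{hcont}. The path also stays Weil--Petersson close to $Z$, since otherwise a subpath would violate Proposition \ref{separate}. So $p$ and $p'$ are joined by a finite chain of points of $Z$, with consecutive points close, on which $h$ is nearly constant.

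Let $p_1$ and $p_2$ be consecutive points. The common nodes of $p_2$ are short on both coordinates of $p_1$, so they do not cross its nodes. Pinching them gives a nearby point $p_3$. By convexity of closed strata, the geodesics from $p_1$ to $p_3$ and from $p_3$ to $p_2$ lie in $Z$. They are short, so $h$ is nearly constant on them, by Theorem \ref{extension}.
\end{proof}

\begin{proposition}\label{tree}
The formula $\Theta((C_u)_{u>t})=\lim_{u\downarrow t}R_u(C_u)$, with the root sent to $*$, defines an equivariant homeomorphism from $\mathbb T$ onto $\overline{\Phi(Z)}\cap\{h>1\}$. It takes height to $h$. If $p\in Z$ and $h(p)>1$, it takes the family of components containing $p$ to $\Phi(p)$.
\end{proposition}

\begin{proof}
Raise a point of $C_u$ along a path which lies in $QF(A)$ after its initial point. The endpoint $p_u$ satisfies $h(p_u)=u$ and $\Phi(p_u)=R_u(C_u)$, and it lies in $C_{u'}$ for all $u'>u$. By Lemma \ref{modulus} the limit therefore exists. Moreover, $d(\Theta(x),R_u(C_u))$ is uniformly small when $u$ is slightly above the height of $x$ and bounded away from $2$. This proves that $\Theta$ is continuous away from the root. The last claim also follows from Lemma \ref{modulus}.

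By Theorem \ref{star} and Corollary \ref{hcont}, a sequence in $\QFh$ tends to $*$ exactly when $h\to2$. This gives continuity of $\Theta$ and of its inverse at the root.

Suppose that $\Theta(x)$ and $\Theta(x')$ are close, with heights in a compact subinterval of $(1,2)$. Then the heights are close. For $u$ slightly above both, the corresponding points $\Phi(p_u)$ and $\Phi(p_u')$ are close. By Lemma \ref{chain}, $p_u$ and $p'_u$ are joined in $Z\cap\{1<h<u+\delta\}$ with $\delta$ small. So $x$ and $x'$ are close in $\mathbb T$. Thus $\Theta$ is injective, and its inverse is uniformly continuous on such ranges of heights.

A Cauchy sequence in $\mathbb T$ whose heights tend to $t\in(1,2)$ converges, because $C_u$ is eventually constant along it for each $u>t$. So the image of $\Theta$ is closed in $\{h>1\}$. It contains $\Phi(Z)\cap\{h>1\}$, and it lies in $\overline{\Phi(Z)}$ by construction.
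\end{proof}

\section{Main Theorem}

\begin{theorem}\label{main}
Let $S$ be a closed oriented surface of genus at least two. Hausdorff dimension extends to a continuous function $h:\QFh\to[1,2]$, and the following hold.
\begin{enumerate}
\item $h^{-1}(2)=\{*\}$, and $h^{-1}(1)$ is the closure of the Fuchsian locus.
\item $\Phi$ takes $U=\{p\in\Qb-Z\ |\ h(p)>1\}$ homeomorphically onto an open subset of $\QFh$.
\item $\{h>1\}$ is the disjoint union of $\Phi(U)$ and $\Theta(\mathbb T)$, where $\Theta$ is the embedding of Proposition \ref{tree}.
\end{enumerate}
\end{theorem}

\begin{proof}
The extension is Corollary \ref{hcont}, and Theorem \ref{star} gives $h^{-1}(2)=\{*\}$. If $h(Q(X_n,Y_n))\to1$, then Proposition \ref{one} and Theorem \ref{extension} give $d(Q(X_n,Y_n),Q(X_n,X_n))\to0$. This proves (1).

Let $p\in U$. Choose $\epsilon$, and then any sufficiently small $\delta$, so that the Weil--Petersson $3\delta$-ball about $p$ has $1+\epsilon\le h\le2-\epsilon$ and stays $\epsilon$ away from $Z$. By Proposition \ref{separate}, a sufficiently short path which starts near $p$ cannot leave the $2\delta$-ball. So there is $\eta>0$ such that every point of $QF(S)$, and hence every point of $\Qb$, whose image lies within $\eta$ of $\Phi(p)$ lies in the closed $2\delta$-ball.

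It follows that $\Phi^{-1}(\Phi(p))=\{p\}$, that the inverse of $\Phi|_U$ is continuous, and that $\Phi(p)\notin\overline{\Phi(Z)}$. A pressure Cauchy sequence within $\eta$ of $\Phi(p)$ lies in the closed $2\delta$-ball, so it is Weil--Petersson Cauchy, again by Proposition \ref{separate}. Its limit therefore lies in $\Phi(U)$, and $\Phi(U)$ is open. This proves (2) and the disjointness in (3).

Finally, let $\rho_n\to x$ with $1<h(x)<2$. If a subsequence approaches $Z$, then $x\in\overline{\Phi(Z)}$ by Theorem \ref{extension}, so $x\in\Theta(\mathbb T)$. Otherwise the sequence stays a definite distance from $Z$. Proposition \ref{separate} then shows that it is Weil--Petersson Cauchy. Its limit $p$ lies in $U$, and $x=\Phi(p)$.
\end{proof}

\begin{corollary}\label{root}
A sequence in $QF(S)$ converges to $*$ if and only if the volumes of its convex cores tend to infinity. In particular, this holds if it converges algebraically to a geometrically infinite group. The point $*$ is fixed by $\Mod(S)$, and $\QFh$ has finite diameter.
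\end{corollary}

\begin{proof}
Combine Theorems \ref{star}, \ref{main} and \ref{facts}(2). For the second sentence, Bishop and Jones \cite{BJ} show that dimension is lower semicontinuous under algebraic convergence, and that it equals $2$ for finitely generated geometrically infinite groups.
\end{proof}

\medskip\noindent{\bf Remarks:}
1) Let $\gamma$ be a separating curve. By Lemmas \ref{raise} and \ref{modulus}, all Fuchsian points $(X,X)$ noded along $\gamma$ have the same image under $\Phi$. So the Weil--Petersson completion of the Fuchsian locus does not inject into $\QFh$.

2) In genus two, $Z$ has one component for each separating curve, so infinitely many branches of $\mathbb T$ meet only at the root. In genus at least three the complex of separating curves is connected, see \cite{Put}. The Fuchsian points of $Z^*$ with a separating node then lie in a single component of each sublevel set. These components define an arc from $h^{-1}(1)$ to $*$ which $\Mod(S)$ fixes pointwise.

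\end{document}
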